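# Strong solutions of the stochastic Hamilton–Jacobi–Bellman equation with controlled, degenerate diffusion

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove existence and uniqueness of the solution pair $(V,\Psi)$ of Peng's stochastic HJB equation in any dimension. The diffusion may depend on the state and the control and may degenerate, and the data are only measurable in $\omega$. The derivatives $D^2V$ and $D\Psi$ are measures, the equation holds as an identity between measures, and $D\Psi+D^2V\sigma^u$ is locally square integrable for every control value $u$. In the superparabolic case we obtain Sobolev solutions. We also solve the linear-quadratic problem with random coefficients, a convex cone constraint and a multidimensional state, and give its optimal feedback.

## 1. Introduction

Let $W$ be an $m$-dimensional Brownian motion with augmented filtration $(\mathcal F_t)$, and write $E_t=E[\,\cdot\mid\mathcal F_t]$. Consider the control problem in $\mathbb R^d$ with random coefficients
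$$dX_s=b(s,X_s,\alpha_s)\,ds+\sigma(s,X_s,\alpha_s)\,dW_s,\qquad X_t=x,$$
$$J(t,x;\alpha)=E_t\Big[g(X_T)+\int_t^Tf(s,X_s,\alpha_s)\,ds\Big],\qquad V(t,x)=\operatorname*{ess\,inf}_\alpha J(t,x;\alpha).$$
Its dynamic programming equation, due to Peng [13], is the backward SPDE
$$-dV=\inf_{u\in U}H^u[V,\Psi]\,dt-\Psi\cdot dW,\qquad V(T)=g, \tag{1.1}$$
$$H^u[V,\Psi]=\tfrac12\sigma^u(\sigma^u)^\top\!:D^2V+\sigma^u:D\Psi+b^u\cdot DV+f^u .$$
Here $\sigma^u=\sigma(\cdot,\cdot,u)$, $A:B=\operatorname{tr}(A^\top B)$, and $D\Psi$ has columns $D\Psi_j$.

Hu, Shi and Xu [6] solve cone-constrained homogeneous problems with a scalar state. Their two BSDEs are (1.1) evaluated at $x=\pm1$, and they ask for the multidimensional case. For $d\ge2$, homogeneity no longer reduces (1.1) to finitely many BSDEs. One must solve (1.1) itself, with the control in $\sigma$ and without ellipticity. The well-posedness of (1.1) with controlled diffusion is a problem posed by Peng [14].

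**Best previous results.**

- *Uncontrolled diffusion.* The equation is then semilinear. Superparabolic equations have Sobolev solutions [13] and a Schauder theory [19]. Cardaliaguet, Seeger and Souganidis [1] construct semiconcave solutions of degenerate equations in which $W$ has a constant coefficient.
- *Viscosity solutions.* Extending [16], Qiu [17] recently proved that $V$ is the unique viscosity solution for general controlled, degenerate $\sigma$, with growth bounds uniform in $u$. That formulation eliminates $\Psi$ and evaluates the Hamiltonian only on test fields.
- *Weak solutions.* For $b=0$ and $\sigma^u=u$, Qiu [15] defines a weak solution through a family of random measures. He obtains gradient estimates in a partially non-Markovian case.
- *Finite-dimensional reductions.* Tang [18] solved the unconstrained linear-quadratic (LQ) problem. Hu and Zhou [7], and then [6], treat cone constraints when $d=1$.

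Sobolev solvability and the semimartingale property of $V$ in the general case are listed as open in [12].

**What is new.** We show that $D^2V$ and $D\Psi$ exist, that the nonlinear Hamiltonian evaluated on them is exactly the drift of $V$, and that this characterizes $(V,\Psi)$. To my knowledge this was not known for general controlled diffusion, even for smooth superparabolic data. We need more regularity in $x$ than the viscosity theory [17] does. Example 4 shows that some such assumption is necessary.

**Sources of ideas.** Doob–Meyer decompositions along flows appear in [15, 18]. The role of $\Psi+\sigma^\top DV$ is known for linear degenerate equations [4]. Semiconcavity as a uniqueness class comes from the deterministic theory [9, 11]; see also [1]. Section 6 adapts Jensen's perturbation lemma [8] and a convexity device used in [2]. The main new tools are the energy estimate of Section 4 and the arguments of Section 7.

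## 2. Results

Let $U$ be a separable metric space with a dense sequence $(u_i)$. The functions $b,\sigma,f$ are predictable and continuous in $(x,u)$, and $g$ is $\mathcal F_T$-measurable. Put $\langle x\rangle=(1+|x|^2)^{1/2}$. We write $D^2w\le M$ if $w-M|x|^2/2$ is concave.

We assume one of the following, with deterministic constants.

**(A) Nonlinear case.** We have $|b|+|\sigma|+|f|+|g|\le K\langle x\rangle$. The functions $b,\sigma,D_xb,D_x\sigma,f,g$ are $K$-Lipschitz in $x$, and $D_x^2f\le K$, $D^2g\le K$. Controls are all predictable $U$-valued processes.

**(B) Convex case with unbounded controls.** The set $U$ is a closed convex subset of a Euclidean space and contains $u_1=0$. The functions $b,\sigma$ are affine in $(x,u)$, with coefficients bounded by $K$. For some $\delta>0$, both $g$ and $f-\delta|u|^2$ are nonnegative and convex in $(x,u)$. Moreover $f+g\le K(\langle x\rangle^2+|u|^2)$, $D_x^2f\le K$ and $D^2g\le K$. Controls are predictable, $U$-valued and square integrable.

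Let $\mathcal C_M$ be the set of functions $w$ on $\mathbb R^d$ such that $D^2w\le M$ and:

- under (A), $w$ is $M$-Lipschitz and $|w(0)|\le M$;
- under (B), $w$ is convex and $0\le w\le M\langle x\rangle^2$.

Such functions satisfy $|Dw|\le C\langle x\rangle$, and $D^2w$ is a measure with $|D^2w|(B_R)\le C_R$.

A *regular field* is an adapted, jointly continuous field $v$ with $v(t,\omega,\cdot)\in\mathcal C_M$ for some deterministic $M$. Let $\mathbb L^p_{\rm loc}$ be the space of predictable fields with $E\int_0^T\!\int_{B_R}|F|^p<\infty$ for all $R$.

**Definition.** A pair $(v,\psi)$ is *admissible* if:

- $v$ is a regular field and $\psi\in\mathbb L^2_{\rm loc}$;
- for a.e. $(t,\omega)$, $D\psi$ is a Radon measure, and the measures $H^u[v,\psi]$, $u\in U$, have a greatest lower bound $H$;
- $E\int_0^T(|D\psi|+|H|)(B_R)\,dt<\infty$ for all $R$.

It is a *strong solution* of (1.1) if, for all $\phi\in C_c^\infty(\mathbb R^d)$ and all $t$,
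$$(v(t),\phi)=(g,\phi)+\int_t^T(H_s,\phi)\,ds-\int_t^T(\psi_s,\phi)\cdot dW_s .$$

We put $\gamma^u=H^u-H\ge0$. The subscripts $\rm a$ and $\rm s$ denote absolutely continuous and singular parts.

**Theorem 1.** *Assume (A) or (B).*

*(i) Equation (1.1) has exactly one strong solution $(V,\Psi)$, and $V$ is the value function.*

*(ii) For every $u$, put $Z^u=\Psi+(\sigma^u)^\top DV$ and $Q^u=D\Psi+D^2V\sigma^u$. Then $DZ^u$ and $Q^u$ are functions, and with $\chi=\langle x\rangle^{-d-5}$,*
$$E\int_0^T\!\!\int\chi\,\big(|Z^u|^2+|DZ^u|^2+|Q^u|^2\big)\,dx\,dt\le C. \tag{2.1}$$
*Under (A), $C$ depends only on $K,T,d,m$.*

*(iii) Each $\gamma^u$ belongs to $\mathbb L^1_{\rm loc}$, and for any $u'\in U$,*
$$H=\inf_{u}\Big\{\tfrac12\sigma^u(\sigma^u)^\top\!:D^2_{\rm a}V+\sigma^u:D_{\rm a}\Psi+b^u\cdot DV+f^u\Big\}dx-\tfrac12\sigma^{u'}(\sigma^{u'})^\top\!:D^2_{\rm s}V. \tag{2.2}$$

*(iv) For every $t$, every control $\alpha$ and a.e. $x$,*
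$$J(t,x;\alpha)-V(t,x)=E_t\int_t^T\gamma^{\alpha_s}(s,X_s^{t,x,\alpha})\,ds .$$

**Theorem 2 (Sobolev solutions).** *Assume (B), or assume (A) and one of the following for some $c>0$.*

*(a) $W=(W',W'')$ and $\sigma=(\sigma',\sigma'')$, the data are adapted to $W'$, and $\sigma''(\sigma'')^\top\ge cI$ for one control value.*

*(b) $\sum_{i\le n}(\sigma^{u_i}-\sigma^{u_1})(\sigma^{u_i}-\sigma^{u_1})^\top\ge cI$ for some $n$.*

*Then $D^2V,D\Psi\in\mathbb L^2_{\rm loc}$. For a.e. $x$, the process $V(\cdot,x)$ is an Itô process satisfying (1.1).*

**Theorem 3 (optimal feedback).** *Assume (B). For a.e. $(t,\omega,x)$, the function $u\mapsto H^u[V,\Psi](t,x)$ has a unique minimizer $\hat u(t,x)$. Redefine $\hat u(t,x)$ as the limit of its averages over balls shrinking to $x$, wherever this limit exists. Then for **every** initial pair $(t,x)$, the unique optimal control and its state satisfy*
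$$\alpha_s=\hat u(s,X_s)\qquad ds\otimes dP\text{-a.e.}$$

**The homogeneous problem.** In (B), let $U$ be a cone, let $b,\sigma$ be linear, and let $f,g$ be positively homogeneous of degree 2. This includes the cone-constrained LQ problem in every dimension. By scaling, $V$ and $\Psi$ are homogeneous of degree 2, so (1.1) is an equation on the unit sphere. For $d=1$ it is the pair of BSDEs of [6, 7].

The singular LQ case also reduces to (B). There $\delta=0$, but $g\ge c|x|^2$ and $|\sigma(t,0,u)|^2\ge c|u|^2$. Subtract $ce^{-\lambda(T-t)}|x|^2$ from $V$. By Itô's formula this adds $ce^{-\lambda(T-t)}(\lambda|x|^2+2x\cdot b+|\sigma|^2)$ to $f$, and this quadratic form is uniformly positive definite for large $\lambda$.

We do not treat nonconvex cones or the nonsmooth dynamics that [6] allows when $d=1$. We do not claim uniqueness for the closed-loop SDE.

**Example 4 (measures are unavoidable).** Take $d=m=1$, $dX=\alpha\,dt+dW$, $U=[-1,1]$, $f=0$, $g=\cos(x-W_T)$ and $T<\pi$. Near $x=W_t$,
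$$V(t,x)=\cos(|x-W_t|+T-t),\qquad \Psi=-\partial_xV .$$
Thus $\Psi$ jumps and $H$ contains the atom $\sin(T-t)\delta_{W_t}$, although the data are smooth.

If instead $U=\{0\}$ and $g=g_0(x-W_T)$, then $V=g_0(x-W_t)$. So $D^2V$ need not be a measure when $g_0$ is only Lipschitz.

## 3. Preliminaries

Constants $C$ depend on $K,\delta,T,M$ and the dimensions. Under (B) they may also depend on a constant control that has been fixed. Conditional expectations are computed with regular conditional distributions, so they are defined for all $x$ at once. We write $\int f$ for the running cost along the trajectory under discussion.

Fix a smooth even probability density $\rho$ supported in $B_1$ and positive on $\bar B_{1/2}$. Put $\rho_\varepsilon=\varepsilon^{-d}\rho(\cdot/\varepsilon)$.

We use dyadic grids $t_k=kh$ with $h=2^{-N}T$. Write $E_k=E_{t_k}$ and
$$S_k^uw(x)=E_k\Big[w\big(X^{t_k,x,u}_{t_{k+1}}\big)+\int_{t_k}^{t_{k+1}}f\Big].$$
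A sequence $(F_k)$ is identified with the field equal to $F_k$ on $(t_k,t_{k+1}]$.

We use four standard facts.

**(F1)** For each control and stopping time $\tau$, the map $y\mapsto X^y_s=X_s^{\tau,y,\alpha}$ is a flow of $C^1$-diffeomorphisms. The flow, its derivative and its inverse are continuous in $(s,y)$. Under (A) this is [10, Theorem 4.6.5]. Under (B), $X^y=X^x+\Phi(y-x)$, where $\Phi$ is the invertible fundamental matrix. We write $\mathcal J=\det DX>0$.

**(F2)** The processes $DX$ and $\mathcal J$ solve linear SDEs with bounded coefficients. For a constant control, so does $\Lambda^y=\chi(X^y)\mathcal J^y/\chi(y)$. Hence their suprema have bounded moments. Over an initial time step $h$, their increments have conditional $L^q$ norm $O(\sqrt h)$ and conditional mean $O(h)$.

The same bounds hold for $X^y$ with an extra factor $\langle y\rangle$, for all controls under (A) and for constant controls under (B). By change of variables,
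$$\int\chi F\,dx=\int\chi(y)\Lambda_s^yF(X_s^y)\,dy. \tag{3.1}$$

**(F3)** Let $w$ be a random element of $\mathcal C_M$, and let $\tau\le\tau'$. Then $y\mapsto E_\tau[w(X_{\tau'}^y)+\int_\tau^{\tau'}f]$ satisfies $D^2\le C$, uniformly over controls. Under (A) it belongs to $\mathcal C_C$. This follows from
$$E_\tau|X^{y+z}-X^{y}|^4\le C|z|^4,\qquad E_\tau|X^{y+z}+X^{y-z}-2X^y|^2\le C|z|^4,$$
where the second difference vanishes under (B).

**(F4)** Let $Y$ be a continuous or discrete-time submartingale and $q\ge2$. Its compensator and martingale part have $L^q$ norms at most $C_q\|\sup|Y|\|_q$ [3, Chapters VI–VII].

**Lemma 5.** *The value function has a version that is a regular field. For stopping times $\tau\le\tau'$ and $\xi\in L^2(\mathcal F_\tau)$,*
$$V(\tau,\xi)=\operatorname*{ess\,inf}_\alpha J(\tau,\xi;\alpha)=\operatorname*{ess\,inf}_\alpha E_\tau\Big[V(\tau',X^{\tau,\xi,\alpha}_{\tau'})+\int_\tau^{\tau'}f\Big]. \tag{3.2}$$
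*Under (B) the first infimum is attained by a unique control on $[\tau,T]$.*

*Proof.* Call the first essential infimum $\mathcal V(\tau,\xi)$. Controls can be pasted on $\mathcal F_\tau$-events, so the costs are directed downward and Bellman's principle (3.2) holds for the family $\mathcal V$ [5].

Under (B), strong convexity gives a unique minimizer. Comparison with the zero control shows that it satisfies $E_\tau\int_\tau^T|\alpha|^2\le C\langle\xi\rangle^2$. In both cases we obtain
$$|\mathcal V(\tau,\xi)-\mathcal V(\tau,\xi')|\le C(\langle\xi\rangle+\langle\xi'\rangle)|\xi-\xi'|. \tag{3.3}$$
The inequalities defining $\mathcal C_C$ hold a.s. at fixed points, by (F3) and, under (B), joint convexity. It remains to construct a continuous version.

Let $X^y$ be the flow of the control $u_1$ from time 0, and put $Y(\tau)=\mathcal V(\tau,X_\tau^y)+\int_0^\tau f$. Then $Y(\tau)\le E_\tau Y(\tau')$, and
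$$j(\tau):=EY(\tau)=\inf\{J(0,y;\alpha):\alpha=u_1\text{ on }[0,\tau]\}.$$

We claim that $j(\tau_n)\to j(\tau)$ when $\tau_n\to\tau$ a.s. Under (A), replacing a control by $u_1$ between $\tau_n$ and $\tau$ changes its cost by $o(1)$, uniformly over controls. Under (B) this holds for each fixed control, so $\limsup j(\tau_n)\le j(\tau)$. The minimizers for $\tau_n$ are bounded in $L^2$, and their weak limit points vanish on $[0,\tau]$. Weak lower semicontinuity gives the reverse inequality.

Hence $(Y(t))$ has a càdlàg version $Y_t$. Approximating $\tau$ from above by finite-valued stopping times gives $Y(\tau)\le Y_\tau$, with equal expectations. So $Y(\tau)=Y_\tau$. The claim now says that $Y$ is a regular submartingale, so its compensator is continuous. Brownian martingales are continuous, and therefore so is $Y$.

For rational $y$, define $V(t,X_t^y)=Y_t-\int_0^tf$. By (3.3) and (F1) this extends to a jointly continuous field with $V(\tau,\xi)=\mathcal V(\tau,\xi)$. ∎

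## 4. The energy estimate

The next estimate takes the place of ellipticity. It uses only semiconcavity and a submartingale inequality.

**Lemma 6.** *Fix $u$. Let $v_k$ be $\mathcal F_{t_k}$-measurable elements of $\mathcal C_M$ with $v_k\le w_k:=S_k^uv_{k+1}$. Put*
$$p=Dv_{k+1}\big(X^{t_k,x,u}_{t_{k+1}}\big),\qquad \vartheta_k(x)^2=E_k|p-E_kp|^2 .$$
*Then, uniformly in $h$,*
$$\sum_kE\int\chi\,(w_k-v_k)\,dx\le C,\qquad \sum_kE\int\chi\,\vartheta_k^2\,dx\le C. \tag{4.1}$$

By (F1), $p$ is defined for a.e. $(\omega,x)$.

*Proof.* Let $X^y$ be the flow of $u$ from time 0. The submartingale $v_k(X^y_{t_k})+\int_0^{t_k}f$ has compensator increments $(w_k-v_k)(X_{t_k}^y)$. By (F4) their sum has $L^2$ norm at most $C\langle y\rangle^2$. The first bound follows from (3.1) and Cauchy–Schwarz.

We have $w_k-v_k\ge0$, and $\Delta(w_k+v_k)\le C$ by (F3). Also $|D\chi|\,|D(w_k+v_k)|\le C\chi$. Integration by parts therefore gives
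$$\int\chi\,(|Dv_k|^2-|Dw_k|^2)=\int(w_k-v_k)\operatorname{div}\big(\chi D(w_k+v_k)\big)\le C\int\chi\,(w_k-v_k). \tag{4.2}$$

Now let $X$ and $\Lambda$ refer to the single step from $(t_k,x)$ to time $t_{k+1}$. Put $\bar p=E_kp$ and $\xi=p-\bar p$. The conditional $L^4$ norms of $p$ and $\xi$ are at most $C\langle x\rangle$. The chain rule and (F2) give
$$Dw_k=E_k[(DX)^\top p]+O(h\langle x\rangle)=\bar p+O(\sqrt h\,\vartheta_k+h\langle x\rangle).$$
Using (F2) again,
$$\begin{aligned}E_k[\Lambda|p|^2]&=|\bar p|^2E_k\Lambda+2\bar p\cdot E_k[(\Lambda-1)\xi]+\vartheta_k^2+E_k[(\Lambda-1)|\xi|^2]\\&\ge|\bar p|^2+\vartheta_k^2-C\sqrt h\,\langle x\rangle\vartheta_k-Ch\langle x\rangle^2\\&\ge|Dw_k|^2+\tfrac12\vartheta_k^2-Ch\langle x\rangle^2 .\end{aligned}$$
Integrate against $\chi$ and apply (3.1) and (4.2):
$$\tfrac12E\!\int\!\chi\vartheta_k^2\le E\!\int\!\chi\,(|Dv_{k+1}|^2-|Dv_k|^2)+CE\!\int\!\chi\,(w_k-v_k)+Ch .$$
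Summing over $k$ proves the second bound. ∎

## 5. Subsolutions

A regular field $v$ is a *subsolution* if $v(t,X_t^{0,y,u})+\int_0^tf$ is a submartingale for every $y$ and every constant control $u$. Since the flow is onto, this implies $v(t_k)\le S_k^uv(t_{k+1})$. By Lemma 5, $V$ is a subsolution.

A *random measure* will mean an adapted Radon measure on $[0,T]\times\mathbb R^d$ that charges no time slice and has finite expected mass on compact sets. Equations are tested against $C_c^\infty(\mathbb R^d)$.

**Proposition 7.** *Let $v$ be a subsolution. There are a field $\psi$ and random measures $\nu^u\ge0$ such that*
$$dv=-H^u[v,\psi]\,dt+\nu^u(dt)+\psi\cdot dW\qquad\text{for every }u. \tag{5.1}$$

*(a) The pair $(v,\psi)$ is admissible and has properties (ii) and (iii) of Theorem 1, with constants depending also on $M$.*

*(b) The **defect** $\nu=\nu^u-\gamma^u\,dt\,dx$ is nonnegative and independent of $u$. Thus*
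$$dv=-H\,dt+\nu(dt)+\psi\cdot dW. \tag{5.2}$$

*(c) If $\nu=0$, then $h^{-1}\big(S^u_kv(t_{k+1})-v(t_k)\big)\to\gamma^u$ in $\mathbb L^1_{\rm loc}$ as $h\to0$.*

*Proof.* **Step 1: the decomposition.** Fix $u$, let $X^y$ be its flow from time 0, and omit the superscript $u$ on coefficients. Doob–Meyer gives
$$Y_t^y:=v(t,X_t^y)+\int_0^tf=v(0,y)+A_t^y+\int_0^t\zeta_s^y\cdot dW_s, \tag{5.3}$$
with $A^y$ continuous and increasing. By (F4), $A_T^y$ and $(\int|\zeta^y|^2)^{1/2}$ have $L^4$ norms at most $C\langle y\rangle^2$. Itô's formula for $(Y^y-Y^{y'})^2$ shows that $y\mapsto\zeta^y$ is continuous in $L^2$. We may therefore choose jointly measurable versions.

Define $Z$ by $Z(t,X_t^y)=\zeta_t^y$. Let $\nu^u$ be the image of $\mathcal J_t^y\,dA_t^y\,dy$ under $(t,y)\mapsto(t,X_t^y)$. By (3.1),
$$E\iint\chi|Z|^2\,dx\,dt+E\iint\chi\,d\nu^u\le C.$$

Let $\sigma_j$ be the columns of $\sigma$. For $\phi\in C_c^\infty$, Itô's formula gives
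$$d[\phi(X)\mathcal J]=\mathcal J\Big[\mathcal G\phi(X)\,dt+\sum_j\operatorname{div}(\phi\sigma_j)(X)\,dW^j\Big],$$
where, almost everywhere,
$$\mathcal G\phi=\operatorname{div}(\phi b)-\tfrac12D^2\!:(\phi\sigma\sigma^\top)+\sum_j\operatorname{div}\big(\sigma_j\operatorname{div}(\phi\sigma_j)\big).$$
Apply the product rule inside $(v(t),\phi)=\int v(t,X_t^y)\phi(X_t^y)\mathcal J_t^y\,dy$. The bounds above justify the stochastic Fubini theorem. With $\psi=Z-\sigma^\top Dv$, the martingale part is $(\psi,\phi)\cdot dW$. The finite variation part is $(\nu^u(dt),\phi)$ plus
$$\Big[-(f,\phi)+(v,\mathcal G\phi)+\sum_j\big(Z_j,\operatorname{div}(\phi\sigma_j)\big)\Big]dt=-(H^u[v,\psi],\phi)\,dt .$$
This proves (5.1) in the sense of distributions. Uniqueness of the semimartingale decomposition shows that $\psi$ does not depend on $u$.

**Step 2: the gradient of $Z$.** With $\Delta W=W_{t_{k+1}}-W_{t_k}$, put
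$$Z_k^h(x)=h^{-1}E_k\big[v(t_{k+1},X^{t_k,x,u}_{t_{k+1}})\,\Delta W\big].$$
In the notation of Lemma 6, $DZ_k^h=h^{-1}E_k[(DX)^\top p\otimes\Delta W]$. Hence $|DZ_k^h|\le C(\vartheta_k/\sqrt h+\langle x\rangle)$, and (4.1) gives $E\iint\chi|DZ^h|^2\le C$.

By (5.3),
$$Z_k^h(X_{t_k}^y)=\frac1hE_k\int_{t_k}^{t_{k+1}}\zeta^y\,ds+\frac1hE_k\Big[\Delta W\int_{t_k}^{t_{k+1}}(dA^y-f\,ds)\Big].$$
The first term tends to $\zeta^y$ in $L^1(dt\otimes dP)$, by martingale convergence on the predictable $\sigma$-field. The second has $L^1$ norm at most $C\langle y\rangle^2\|\max_k|\Delta W|\|_2$, which tends to 0.

For fixed $\omega$, the Jacobians are locally bounded above and below. Lusin's theorem then gives $Z(t,X_{t_k}^y)\to Z(t,X_t^y)$ locally in measure. Changing variables, $Z^h\to Z$ locally in measure. Lower semicontinuity of the Dirichlet integral and Fatou's lemma give $E\iint\chi|DZ|^2\le C$.

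The $j$-th column of $Q^u$ is $DZ_j-(D\sigma_j)^\top Dv$, so (2.1) follows. In particular $D\psi=Q^u-D^2v\,\sigma^u$ is a measure, with the integrability required for admissibility.

**Step 3: the Hamiltonian.** For a.e. $(t,\omega)$ we have $D_{\rm s}\psi=-D_{\rm s}^2v\,\sigma^u$ for all $u_i$, and hence for all $u$ by continuity. Direct expansion gives
$$H^u-H^{u'}=\tfrac12(\sigma^u-\sigma^{u'}):(Q^u+Q^{u'})+(b^u-b^{u'})\cdot Dv+f^u-f^{u'}. \tag{5.4}$$
So all the $H^u$ have the same singular part, which equals $-\frac12\sigma^{u}(\sigma^{u})^\top\!:D^2_{\rm s}v$. This gives (2.2), provided the infimum there is locally integrable.

Under (A) that infimum is bounded on $B_R$ by $C_R(1+|D^2_{\rm a}v|+|D_{\rm a}\psi|)$ in absolute value.

Under (B) we have $0\le D^2v\le M$, so $D\psi\in\mathbb L^2_{\rm loc}$. The function $u\mapsto H^u-\delta|u|^2$ is convex, so $H^u$ has a unique minimizer $\hat u$. Comparison with $u=0$ and strong convexity give
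$$|\hat u|\le C(\langle x\rangle+|D\psi|),\qquad \delta|u-\hat u|^2\le\gamma^u\le C(\langle x\rangle^2+|u|^2+|D\psi|^2). \tag{5.5}$$
This proves (a).

By (5.1), $\nu^u-\gamma^u\,dt\,dx$ is independent of $u$. It is at least $-\gamma^{u_i}\,dt\,dx$ for every $i$, and $\inf_i\gamma^{u_i}=0$. This proves (b).

**Step 4: consistency.** If $\nu=0$, the definition of $\nu^u$ gives
$$A_t^y=\int_0^t\gamma^u(s,X_s^y)\,ds\quad\text{for a.e. }y. \tag{5.6}$$
Let $a_k^h\ge0$ be the quotient in (c). Then $a_k^h(X_{t_k}^y)=h^{-1}E_k[A^y_{t_{k+1}}-A^y_{t_k}]$. As in Step 2, $a^h\to\gamma^u$ locally in measure. By (3.1) and dominated convergence,
$$E\iint\chi a^h=\int\chi(y)\,E\sum_k\Lambda^y_{t_k}(A^y_{t_{k+1}}-A^y_{t_k})\,dy\longrightarrow E\iint\chi\gamma^u .$$
Scheffé's lemma proves (c). ∎

The next lemma is an Itô–Wentzell formula averaged over the initial point.

**Lemma 8.** *Let $(v,\psi)$ be admissible and satisfy (5.2) with a random measure $\nu\ge0$. Let $X^y=X^{\tau,y,\alpha}$ for any stopping time and control. Let $0\le\pi\in C_c(\mathbb R^d)$, and let $m_s$ be the density of the image of $\pi\,dy$ under $X_s$. Then*
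$$\int\pi(y)\Big[v(t,X_t^y)+\int_\tau^tf\Big]dy-\int_\tau^t\!\!\int m_s(z)\big[\gamma^{\alpha_s}(s,dz)\,ds+\nu(ds,dz)\big] \tag{5.7}$$
*is a martingale on $[\tau,T]$. In particular, every strong solution is a subsolution with zero defect.*

*Proof.* Denote convolution with $\rho_\eta$ by a superscript $\eta$. The Itô–Wentzell formula [10, Theorem 3.3.1] applies to the smooth field $v^\eta$ and gives
$$d[v^\eta(s,X_s)]+f\,ds=\big[(\gamma^{\alpha_s})^\eta+r_\eta\big](X_s)\,ds+\nu^\eta(ds,X_s)+(\psi^\eta+\sigma^\top Dv^\eta)(X_s)\cdot dW_s .$$
Here $r_\eta=H^{\alpha_s}[v^\eta,\psi^\eta]-(H^{\alpha_s}[v,\psi])^\eta$. The coefficients are locally Lipschitz in $x$, and $D^2v$ and $D\psi$ are measures. Therefore
$$\int_{B_R}|r_\eta|\,dx\le C_R\,\eta\,\big(1+|\alpha_s|+|D\psi|(B_{R+1})\big),$$
where $|\alpha_s|$ is omitted under (A). The nonnegative measure $\gamma^{\alpha_s}(dz)\,ds$ is a.s. locally finite, as one sees by testing against a smooth cutoff.

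Integrate against $\pi(y)\,dy$. For fixed $\omega$, the function $m$ is continuous with compact support in $(s,z)$. As $\eta\to0$, the finite variation terms therefore converge, and the stochastic integrands converge in $L^2(ds)$ a.s. Thus (5.7) is a local martingale.

Its first term has an integrable supremum, and the subtracted term is increasing. By localization the subtracted term is integrable, so (5.7) is a martingale.

For the last assertion take $\nu=0$, $\tau=0$ and $\alpha=u$, and let $\pi$ approach a point mass. This shows that a strong solution is a subsolution. Uniqueness of the semimartingale decomposition identifies its defect as zero. ∎

## 6. Comparison

**Proposition 9.** *If $(v,\psi)$ is a strong solution and $w$ is a subsolution with $w(T)=g$, then $w\le v$.*

*Proof.* **Step 1: a test function.** For $R\ge1$ let $\ell(y)=\langle y\rangle^4/(R^2+\langle y\rangle^2)$. With $C$ independent of $R$,
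$$\frac{\langle y\rangle^2}{1+R^2}\le\ell\le\langle y\rangle^2,\qquad \langle y\rangle|D\ell|+\langle y\rangle^2|D^2\ell|\le C\ell .$$
For $\varepsilon,\eta>0$ and $|p|\le r:=\eta/(1+R^2)$, put
$$\phi_p(t,x,y)=e^{\lambda(T-t)}\Big(\frac{|x-y|^2}{\varepsilon}+\eta\,\ell(y)\Big)+p\cdot y .$$
Let $\mathcal L^u$ be the generator of two states driven by the same $W$ and the same control $u$. There are $\lambda$ and $C_1$, independent of $u,R,\varepsilon,\eta$, such that
$$(\partial_t+\mathcal L^u)\phi_p\le-|x-y|^2/\varepsilon+C_1\eta|u|^2 .$$
The last term is absent under (A).

Under (A) take $\theta=\eta=1$. Under (B) take $\theta\in(0,1)$ and $\eta=\delta(1-\theta)/(2C_1)$. For small $\varepsilon$ we then have
$$(\partial_t+\mathcal L^u)\phi_p+\theta f^u(x)-f^u(y)\le K^2\varepsilon,\qquad \theta g(x)-g(y)-\phi_p(T,x,y)\le K^2\varepsilon. \tag{6.1}$$
Under (A) this follows from the Lipschitz bounds. Under (B), note that a nonnegative function with $D^2\le K$ has a Lipschitz square root. Hence
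$$\theta f^u(x)-f^u(y)\le-\tfrac12(1-\theta)\delta|u|^2+C_\theta|x-y|^2,$$
and similarly $\theta g(x)-g(y)\le C_\theta|x-y|^2$.

For now assume that, uniformly in $(t,\omega,p)$,
$$\theta w(t,x)-v(t,y)-\phi_p(t,x,y)\to-\infty\quad\text{as }|x|+|y|\to\infty. \tag{6.2}$$
This is automatic under (A).

**Step 2: a discrete maximum principle.** Let $M_k(p)$ be the maximum over $(x,y)$ of the function in (6.2) at time $t_k$. Choose maximizers $(x_k(p),y_k(p))$ that are $\mathcal F_{t_k}$-measurable and jointly measurable in $(\omega,p)$. They lie in a deterministic ball $B_{R'}$ independent of $h$.

Fix $n$ and put
$$e_k=\min_{i\le n}h^{-1}\big(S_k^{u_i}v(t_{k+1})-v(t_k)\big)\ge0 .$$
Start two states at $x_k(p)$ and $y_k(p)$. Use for both the control attaining $e_k(y_k(p))$, and bound $M_{k+1}(p)$ from below by evaluating at their endpoints. The subsolution inequality for $w$, Itô's formula for $\phi_p$ and (6.1) give
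$$M_k(p)\le E_kM_{k+1}(p)+h\,e_k(y_k(p))+K^2\varepsilon h. \tag{6.3}$$

**Step 3: averaging over $p$.** The point $y=y_k(p)$ maximizes $G(y)-p\cdot y$, where
$$G(y)=\sup_x\,[\theta w(t_k,x)-v(t_k,y)-\phi_0(t_k,x,y)].$$
Since $v$ is semiconcave, $D^2G\ge-L$ for a deterministic $L$ independent of $h$. With $y'=y_k(p')$, we have for all $z$
$$G(y)+p\cdot(z-y)-\tfrac L2|z-y|^2\le G(z)\le G(y')+p'\cdot(z-y').$$
Take $z=y+(p-p')/L$, and add the inequality obtained by exchanging $p$ and $p'$. The result is $|p-p'|^2\le L(p'-p)\cdot(y-y')$.

So $p\mapsto y_k(p)$ has an $L$-Lipschitz inverse, and
$$\int_{B_r}e_k(y_k(p))\,dp\le L^d\int_{B_{R'}}e_k\,dy .$$
Average (6.3) over $p\in B_r$ and iterate. For a grid time $t$ and any $x$,
$$\theta w(t,x)-v(t,x)\le e^{\lambda T}\eta\,\ell(x)+K^2\varepsilon(1+T)+\frac{L^d}{|B_r|}E_t\sum_kh\int_{B_{R'}}e_k\,dy .$$
By Proposition 7(c), the expectation of the last sum tends to $E\int_0^T\!\int_{B_{R'}}\min_{i\le n}\gamma^{u_i}$ as $h\to0$. This tends to 0 as $n\to\infty$. Now let $\varepsilon\to0$ and $R\to\infty$. By continuity, $\theta w\le v$ everywhere. This finishes case (A).

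**Step 4: case (B).** The set of $\theta\in[0,1]$ with $\theta w\le v$ is closed and contains 0. Suppose its maximum $\theta_0$ is less than 1. Choose $\theta_0<\theta<\theta'<1$ such that
$$M(\theta'-\theta_0)<\eta=\delta(1-\theta)/(2C_1).$$
Since $\sqrt w$ is Lipschitz,
$$\theta w(t,x)-v(t,y)\le M(\theta'-\theta_0)\langle y\rangle^2+C_{\theta,\theta'}|x-y|^2 .$$
Because $\ell(y)/\langle y\rangle^2\to1$ at infinity, (6.2) holds for small $\varepsilon$. Steps 2 and 3 give $\theta w\le v$, a contradiction. ∎

## 7. The value function has no defect

In this section $\Psi$ and $\nu$ are the objects given by Proposition 7 for $v=V$.

**Lemma 10.** *The absolutely continuous part of $\nu$ with respect to $dt\,dx$ vanishes.*

*Proof.* Let $a$ be the minimum of 1 and the density of that part. Fix $R$ and $L\ge2$, and put $\varepsilon=\sqrt h/L$.

Fix $k$ and $x\in B_R$. For a control $\alpha$, write $X^y=X^{t_k,y,\alpha}$ and
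$$F(y)=E_k\Big[V(t_{k+1},X^y_{t_{k+1}})+\int_{t_k}^{t_{k+1}}f\Big].$$
By (3.2), choose $\alpha$ with $E[F(x)-V(t_k,x)]\le h^2$. Under (B) take the optimal control. By (F3), $F*\rho_\varepsilon(x)\le F(x)+C\varepsilon^2$. Lemma 8 therefore gives
$$E\int_{t_k}^{t_{k+1}}\!\!\int\rho_\varepsilon(y-x)\,a(s,X_s^y)\,dy\,ds\le h^2+C\varepsilon^2+E(V-V*\rho_\varepsilon)(t_k,x). \tag{7.1}$$

Under (A) put $\mu_k=0$. Under (B) put $\mu_k=E[S_k^0V(t_{k+1})-V(t_k)]$. In that case strong convexity of the one-step cost gives $\delta E\int_{t_k}^{t_{k+1}}|\alpha|^2\le\mu_k(x)$. In both cases $\sum_k\int_{B_R}\mu_k\le C_R$, by (4.1).

For $|y-x|\le\varepsilon$ and $s\in[t_k,t_{k+1}]$, we have $E|X_s^y-x|^2\le C_R(h+\mu_k(x))$. Hence the event
$$\{|X_s^y-x|\le L\sqrt h,\ \ \mathcal J_s^y\ge\tfrac12\}$$
fails with probability at most $C_R[L^{-2}(1+\mu_k(x)/h)+h]$.

Replace $a(s,X_s^y)$ by $a(s,x)$ in (7.1). On this event, estimate the error by the substitution $z=X_s^y$. Off it, use $0\le a\le1$. We obtain
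$$\begin{aligned}E\int_{t_k}^{t_{k+1}}a(s,x)\,ds\le{}&C_R\big[h^2+L^{-2}(h+\mu_k(x))\big]+E(V-V*\rho_\varepsilon)(t_k,x)\\&+CL^{2d}E\int_{t_k}^{t_{k+1}}\operatorname*{avg}_{z\in B(x,L\sqrt h)}|a(s,z)-a(s,x)|\,ds .\end{aligned}$$
The control no longer appears in this inequality.

Integrate against $0\le\phi\in C_c^\infty(B_R)$ and sum over $k$. For each $k$,
$$(V-V*\rho_\varepsilon,\phi)=(V,\phi-\phi*\rho_\varepsilon)=O(\varepsilon^2)=O(hL^{-2}).$$
The last term contributes $o(1)$ as $h\to0$, by continuity of translations in $L^1$. Thus $E\iint\phi\,a\le C_\phi L^{-2}$. Let $L\to\infty$. ∎

It remains to exclude a singular part.

**Lemma 11.** *Under (A), $\nu=0$.*

*Proof.* It suffices to show that $\nu^{u_1}$ is absolutely continuous. Let $X^y$ be the flow of $u_1$ from time 0, and use the notation (5.3).

**Step 1: a compactness criterion.** Let $v^n$ be adapted with values in a fixed $\mathcal C_M$, and suppose $v^n(t,x)\to V(t,x)$ in probability for all $x$ and all dyadic $t$. Let $a^n\ge0$ be predictable fields such that, for a.e. $y$,
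$$v^n(t,X_t^y)+\int_0^tf-\int_0^t\tilde a^n(s,y)\,ds$$
is a martingale, where $\tilde a^n(s,y)=a^n(s,X_s^y)$. We also allow the discrete version, in which $t$ runs over grids of vanishing mesh and $\tilde a^n(s,y)=a^n(s,X^y_{t_k})$ on $(t_k,t_{k+1}]$.

*Claim.* If $(a^n)$ is uniformly integrable on every $[0,T]\times\Omega\times B_R$, then $\nu^{u_1}$ is absolutely continuous.

Let $\Omega_L$ be the event that $|X_s^y|+1/\mathcal J_s^y\le L$ for all $s$ and all $y\in B_R$. By change of variables, $(\tilde a^n)$ is uniformly integrable on $[0,T]\times\Omega_L\times B_R$. By (F4), the complement of $\Omega_L$ contributes at most $C_RP(\Omega_L^c)^{1/2}$ to its integral. This tends to 0 as $L\to\infty$.

So $(\tilde a^n)$ is uniformly integrable, and a subsequence converges weakly in $L^1$ to a predictable $\tilde a$. For every Borel set $B\subset B_R$, the process $\int_B(Y_t^y-\int_0^t\tilde a\,ds)\,dy$ is then a martingale. Uniqueness in the Doob–Meyer decomposition gives $dA_t^y\,dy=\tilde a\,dt\,dy$. This proves the claim.

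**Step 2: finite $U$.** Define $v_k^h=\min_iS_k^{u_i}v^h_{k+1}$, with terminal value $g$. By backward induction, this is the value over controls that are constant on the grid cells. By (F3) it lies in a fixed $\mathcal C_M$. Such controls are dense for convergence in measure, and the cost is continuous for that convergence. Hence $v^h\to V$ at dyadic times.

Lemma 6 applies to $v^h$ for each $u_i$; call the resulting quantities $\vartheta_k^i$. Let $X^i$ be the one-step endpoint from $(t_k,x)$ under $u_i$. Semiconcavity gives
$$v^h_{k+1}(X^1)-v^h_{k+1}(X^i)\le Dv^h_{k+1}(X^i)\cdot(X^1-X^i)+C|X^1-X^i|^2 .$$
Split the gradient into its conditional mean and the remainder, and use (F2). On $B_R$ we get
$$0\le a_k^h:=h^{-1}\big(S_k^{u_1}v^h_{k+1}-v_k^h\big)\le C_R\Big(1+h^{-1/2}\sum_i\vartheta_k^i\Big).$$
By (4.1), $a^h$ is bounded in $\mathbb L^2_{\rm loc}$. Step 1 and Lemma 10 give $\nu=0$.

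**Step 3: general $U$.** Let $V^n$ be the value function for the control set $\{u_1,\dots,u_n\}$. These fields take values in a fixed $\mathcal C_M$, and $V^n\downarrow V$ by the same density argument. By Step 2 they have zero defect. By (5.6), Step 1 applies with $a^n=\gamma^{u_1,n}$, once we prove uniform integrability.

Put
$$\eta_l(t,\omega)=\sup_i\min_{j\le l}\sup_{B_R}|\sigma^{u_i}-\sigma^{u_j}| .$$
By the Arzelà–Ascoli theorem, $\eta_l\to0$ pointwise and boundedly. We have $Q^{u_i,n}-Q^{u_j,n}=D_{\rm a}^2V^n(\sigma^{u_i}-\sigma^{u_j})$. So for $n\ge l$, (5.4) gives on $B_R$
$$a^n\le C_R\Big(1+\sum_{j\le l}|Q^{u_j,n}|\Big)+C_R\,\eta_l\,|D_{\rm a}^2V^n| .$$
For fixed $l$, the first term is bounded in $L^2$ uniformly in $n$, by (2.1). Since $|D^2V^n|(B_R)\le C_R$, the second has $L^1$ norm at most $C_RE\int_0^T\eta_l\,dt$. This tends to 0 as $l\to\infty$, so $(a^n)$ is uniformly integrable. ∎

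**Lemma 12.** *Under (B), $\nu=0$.*

*Proof.* Let $\alpha$ be optimal from $(\tau,x)$, with state $X$ and fundamental matrix $\Phi$, where $\Phi_\tau=I$. The function $J(\tau,\cdot\,;\alpha)-V(\tau,\cdot)$ vanishes at $x$. It satisfies $D^2\le C$, because $V$ is convex. Lemma 8 with $\pi=\rho_\kappa(\cdot-x)$ and (5.5) give
$$E_\tau\int_\tau^T\!\!\int m_r^\kappa(z)\big[\delta|\alpha_r-\hat u(r,z)|^2\,dz\,dr+\nu(dr,dz)\big]\le C\kappa^2, \tag{7.2}$$
where $m_r^\kappa(z)=\rho_\kappa(\Phi_r^{-1}(z-X_r))/\det\Phi_r$.

Fix $s<t$, $x\in B_R$ and $\varepsilon\le\frac12$. Put $\tau_0=s$. Given $\tau_i$, restart the optimal trajectory from $(\tau_i,x)$. Let $\tau_{i+1}$ be the first time that $|X-x|$ or $|\Phi-I|$ reaches $\varepsilon$, capped at $t$.

We first bound the number of restarts. By the Itô isometry,
$$\varepsilon^2P(\tau_{i+1}<t\mid\mathcal F_{\tau_i})\le C_RE_{\tau_i}\int_{\tau_i}^{\tau_{i+1}}(1+|\alpha_r|^2)\,dr .$$
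Take $\kappa=c\varepsilon$ with $c\le1$, and use
$$|\alpha_r|^2\le2\int m_r^\kappa|\alpha_r-\hat u|^2\,dz+2\int m_r^\kappa|\hat u|^2\,dz .$$
On $[\tau_i,\tau_{i+1}]$ we have $m^\kappa\le C(c\varepsilon)^{-d}1_{B(x,3\varepsilon)}$. Put $q_\varepsilon(r,x)=1+\operatorname{avg}_{B(x,3\varepsilon)}|\hat u(r,\cdot)|^2$. Choosing $c=c(R)$ small in (7.2), we obtain
$$\varepsilon^2P(\tau_{i+1}<t\mid\mathcal F_s)\le\tfrac12\varepsilon^2P(\tau_i<t\mid\mathcal F_s)+C_RE_s\int_{\tau_i}^{\tau_{i+1}}q_\varepsilon\,dr .$$
Summing over $i$ gives
$$\varepsilon^2\sum_iP(\tau_i<t\mid\mathcal F_s)\le2\varepsilon^2+C_RE_s\int_s^tq_\varepsilon\,dr<\infty. \tag{7.3}$$
In particular, $\tau_i=t$ for large $i$, almost surely.

Now take $\kappa=8\varepsilon$. On $[\tau_i,\tau_{i+1}]$ we have $m^\kappa\ge C^{-1}\varepsilon^{-d}1_{B(x,\varepsilon)}$. Apply (7.2) at each $\tau_i<t$, and sum using (7.3):
$$\varepsilon^{-d}E_s\,\nu\big((s,t]\times B(x,\varepsilon)\big)\le C\varepsilon^2+C_RE_s\int_s^tq_\varepsilon(r,x)\,dr .$$
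Integrate against $0\le\phi\in C_c(B_R)$ and let $\varepsilon\to0$. It follows that
$$C_R\int_0^t\!\!\int\phi\,(1+|\hat u|^2)\,dx\,dr-\int_0^t\!\!\int\phi\,d\nu$$
is a submartingale. It is continuous and of finite variation, so it is nondecreasing. Hence $\nu\le C_R(1+|\hat u|^2)\,dt\,dx$ on $B_R$, and Lemma 10 gives $\nu=0$. ∎

## 8. Proofs of the theorems

**Theorem 1.** By Proposition 7 and Lemmas 11 and 12, $(V,\Psi)$ is a strong solution and satisfies (ii) and (iii). Any two strong solutions are subsolutions, by Lemma 8. Their first components therefore agree, by Proposition 9. Their second components agree by uniqueness of the semimartingale decomposition. Part (iv) is Lemma 8 on $[t,T]$ with $\nu=0$ and arbitrary $\pi$. ∎

**Theorem 2.** Under (B), $D^2V$ is bounded.

In case (b), $D^2V(\sigma^{u_i}-\sigma^{u_1})=Q^{u_i}-Q^{u_1}\in\mathbb L^2_{\rm loc}$ for each $i$. The spanning condition gives $D^2V\in\mathbb L^2_{\rm loc}$.

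In case (a), the schemes $v^h$ of Lemma 11 are adapted to $W'$, by backward induction and independence of increments. So are their limits $V^n$ and $V$. Hence $(V,\phi)$ has zero covariation with $W''$, and the corresponding components of $\Psi$ vanish. The corresponding block of $Q^u$ is therefore $D^2V\sigma''$. Again $D^2V\in\mathbb L^2_{\rm loc}$.

In every case $D\Psi=Q^u-D^2V\sigma^u\in\mathbb L^2_{\rm loc}$, so $H$ is a function. The stochastic Fubini theorem gives (1.1) for a.e. $x$. ∎

**Theorem 3.** The minimizer $\hat u$ was obtained in (5.5). Apply (7.2) with $\tau=t$ and $\kappa=2^{-j}$, and sum over $j$. For a.e. $(s,\omega)$,
$$\int m_s^{2^{-j}}(z)\,|\alpha_s-\hat u(s,z)|^2\,dz\to0 .$$
For fixed $(s,\omega)$ there is $c>0$ such that $m_s^\kappa\ge c\kappa^{-d}$ on $B(X_s,c\kappa)$ for all $\kappa$. Hence the average of $|\alpha_s-\hat u(s,\cdot)|^2$ over $B(X_s,r)$ tends to 0 as $r\to0$. Thus $X_s$ is a Lebesgue point of $\hat u(s,\cdot)$, with value $\alpha_s$. ∎
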